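# Fokker–Planck equations beyond the finite-energy threshold: an energy inequality and stationary solutions for 3D Navier–Stokes with space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Da Prato, Flandoli and Röckner solved the Fokker–Planck equation of the stochastic Navier–Stokes system when the stochastic convolution takes values in $L^2$. We remove this restriction. In dimension three our range includes space-time white noise. In dimension two the noise may be almost half a derivative rougher than white. We prove a Leray-type energy inequality, uniformly in the ultraviolet cutoff, and obtain global and stationary solutions as limits of Galerkin approximations. We also strengthen their abstract existence theorem.

## 1. Results

### 1.1 Setting

Let $d\in\{2,3\}$ and $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, with normalized measure. Let $H^r$ be the Sobolev space of real, mean-zero, divergence-free fields, with $\|u\|_{H^r}^2=\sum|k|^{2r}|\hat u(k)|^2$. Write $H=H^0$, $\|\cdot\|$ for the $L^2$ norm, and $\mathbb P$ for the Leray projection. Let $(e_i)$ be the real trigonometric basis of $H$, with wave vectors $\pm k_i$. We consider

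$$du=\big(\Delta u-\mathbb P\operatorname{div}(u\otimes u)\big)dt+dW,\qquad W=\sum_i\sqrt{q(k_i)}\,B_ie_i. \tag{1}$$

The $B_i$ are independent Brownian motions, and $q$ is even with

$$0\le q(k)\le q_0|k|^{-\varepsilon}.$$

Space-time white noise is $q\equiv1$, $\varepsilon=0$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For dyadic $N$ put $P_N=\chi(|\nabla|/N)$ and $\Delta_N=P_N-P_{N/2}$. For $u\in H^{-1}$ let $u_i=\langle u,e_i\rangle$ and

$$f^i_N(u)=\int (P_Nu\otimes P_Nu):\nabla e_i,\qquad f^i(u)=\lim_{N\to\infty}f_N^i(u)$$

where the limit exists. On $H$ this is the usual nonlinearity. The Kolmogorov operator is

$$L=\partial_t+\sum_i\tfrac12q(k_i)\partial_i^2+\sum_i\big(-|k_i|^2u_i+f^i(u)\big)\partial_i .$$

A *solution of the Fokker–Planck equation* is a weakly continuous family $(\mu_t)_{t\ge0}$ of probability measures on $H^{-1}$ with two properties for every $T$. First, $u_i$ is integrable and $f_N^i\to f^i$ almost everywhere and in $L^1$, with respect to $\mu_t\,dt$ on $[0,T]$. Second,

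$$\int_0^T\!\!\int LF\,d\mu_t\,dt+\int F(\cdot,0)\,d\mu_0=0 \tag{2}$$

for all cylindrical $F\in C_b^{2,1}$ with $F(\cdot,T)=0$. A *martingale solution* is a probabilistically weak solution of (1), tested against each $e_i$, with nonlinearity $f^i$.

### 1.2 Previous results

Theorem 4 of Da Prato, Flandoli and Röckner [DFR] solves (2) for $q=|k|^{-\varepsilon}$ with $\varepsilon>0$ if $d=2$ and $\varepsilon>1$ if $d=3$. The initial law needs a moment of order greater than $2$. These are exactly the ranges in which the stochastic convolution lies in $L^2$. For trace-class noise see [FG, BDRS]. To my knowledge, the best results beyond these ranges are the following.

* **$d=3$.** For white noise, Zhu and Zhu [ZZ] proved local well-posedness. Hofmanová, Zhu and Zhu [HZZ] constructed infinitely many global solutions for $0\le\varepsilon\le1$ by convex integration. They point out that no energy inequality or compactness argument is available for $\varepsilon\le1$, and that existence of an invariant measure for white noise is open.
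* **$d=2$.** At $\varepsilon=0$, global solutions are due to Da Prato and Debussche [DD] and to Hairer and Rosati [HR]. Hairer and Zhao [HZ] obtained time-uniform bounds and an invariant measure when $\limsup_{k\to\infty}q(k)$ is small. Lü and Zhu [LZ1, LZ2] reach $\varepsilon>-2/3$ by convex integration, including non-unique stationary solutions.

### 1.3 New results

Let $\Pi_n$ be the projection onto $|k|\le n$, and let $W^m=\Pi_mW$. We use the Galerkin systems in $\Pi_nH$,

$$du=\big(\Delta u-\Pi_n\mathbb P\operatorname{div}(u\otimes u)\big)dt+dW^m,\qquad n\ge m^2. \tag{3}$$

**Theorem A.** *Assume*

$$d=2,\ \varepsilon>-1\qquad\text{or}\qquad d=3,\ \varepsilon>-\tfrac1{500}.$$

*There are $\beta\le0.501$ and $C<\infty$, depending only on $d,\varepsilon,q_0$, such that the following holds. Put*

$$\mathcal B=\{z\in H^{-1}:\|\Delta_Nz\|_\infty\le CN^\beta\ \ \forall N\},\qquad \mathcal E_j(u)=\inf_{z\in\mathcal B}\|u-z\|_{H^j}^2 .$$

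*(i) For every probability measure $\mu_0$ on $H$ with finite second moment, the Fokker–Planck equation has a solution such that, for all $t\ge0$,*

$$\int\mathcal E_0\,d\mu_t+\int_0^t\!\!\int\mathcal E_1\,d\mu_r\,dr\le\int\|u\|^2d\mu_0+Ct. \tag{4}$$

*The $\mu_t$ are the marginals of a martingale solution with paths in $C([0,\infty);H^{-1})$.*

*(ii) There is a stationary martingale solution. Its marginal $\mu$ is a time-independent solution of the Fokker–Planck equation, and $\int\mathcal E_1\,d\mu\le C$.*

*Both processes are limits in law of solutions of (3), along a sequence $m\to\infty$.*

For 3D white noise, the energy inequality, the tightness of the approximations and the stationary solution are new. In 2D no smallness is needed, and the range exceeds that of convex integration.

The value $-1$ is a natural barrier in 2D. For $q=|k|^{-\varepsilon}$, the variance of $f_N^i$ under the invariant law of the linear equation is of order $\sum_{0<|k|\le N}|k|^{-4-2\varepsilon}$, which diverges when $\varepsilon\le-1$. The value $-1/500$ is not optimized. Uniqueness is not claimed.

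The second result concerns the abstract setting of [DFR]. Here $H$ is any separable Hilbert space with orthonormal basis $(e_i)$, and $E\subset H$ is a continuously embedded separable Banach space containing all $e_i$. Let $a^i\ge0$, $0<\alpha_i^2\to\infty$ and $\sum a^i/\alpha_i^2<\infty$. Put $Ae_i=-\alpha_i^2e_i$, $\|x\|_V^2=\sum\alpha_i^2x_i^2$, and

$$L=\partial_t+\sum a^i\partial_i^2+\sum\big(-\alpha_i^2x_i+f^i(x,t)\big)\partial_i,\qquad O_t=\sum_i\sqrt{2a^i}\int_0^te^{-\alpha_i^2(t-r)}dB_i(r)\,e_i .$$

**Theorem B.** *Let the $f^i$ be continuous on $H\times[0,T]$, with $|f^i|\le C_i(1+\|x\|_H^{p_0})$ and $p_0\ge1$. Suppose that $O_{t_0}\in E$ almost surely for one $t_0>0$. Suppose also that, for some $\eta<1$ and some $k\in[1,\infty)$,*

$$\sum_if^i(v+z,t)v_i\le\eta\|v\|_V^2+C(1+\|v\|_H^2)(1+\|z\|_E^k) \tag{5}$$

*for all $v,z\in\operatorname{span}(e_i)$. Then for every $\mu_0$ with finite $p_0$-th moment there is a measurable family of probability measures on $H$ satisfying (2) and $\int_0^T\!\int\|x\|_H^{p_0}d\mu_t\,dt<\infty$.*

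This contains [DFR, Theorem 4]. It allows any power of $\|z\|_E$ in front of $\|v\|_H^2$, where [DFR] allows only the power $2$. It also drops their local Lipschitz hypothesis, their assumption on $Z^\lambda$ as $\lambda\to\infty$, and the extra initial moment.

### 1.4 Method

We write $u=v+Z$. The obstruction to an energy estimate is $v\cdot\nabla Z$, which is not in $H^{-1}$. We therefore construct $Z$ so that it is approximately transported by $v$.

Every particle of the flow of $v$ carries its own copy of the small-scale equation. Seen from that particle, the noise has its original law, whatever $v$ is. The field $Z$ is glued from these copies, and the gluing errors are *linear* in $\nabla v$, with a small constant.

Several ingredients are borrowed:

* Leaving the low modes of the noise to Itô's formula comes from [HZ].
* Stochastic objects adapted to the data appear in [BC].
* The estimates along the flow use ideas of [DL, CD].
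* The gluing is in the spirit of reconstruction [Ha], and Lemma 2(b) uses a paracontrolled commutator [GIP].
* Cameron–Martin estimates replace diagram expansions, as in [LOTT].

## 2. The a priori estimate

Decrease $\varepsilon$ if necessary, so that $\kappa=(d-2-\varepsilon)/2\ge0$. If $d=3$, put $\beta=0.501$ and $\alpha=1/50$. If $d=2$, choose $\beta\in(\max(\kappa,0.49),\frac12)$ and put $\alpha=\frac12-\beta$. Let $s=\frac12-\frac\alpha{10}$. In both cases

$$\kappa<\beta\le\tfrac12+\tfrac\alpha{20},\quad \alpha\le\tfrac1{50},\quad s+\beta<1,\quad \beta-s\le\tfrac{3\alpha}{20},\quad 2\beta+\tfrac{\alpha d}2<\tfrac d2. \tag{6}$$

The letter $\theta$ denotes a positive exponent depending only on these parameters. It may decrease from line to line.

**Proposition 1.** *Every solution of (3) with $\mathbb E\|u_0\|^2<\infty$ has a continuous adapted decomposition $u=v+Z$ with $\|\Delta_NZ_t\|_\infty\le CN^\beta$ for all $N,t$, and*

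$$\mathbb E\|v_T\|^2+\mathbb E\int_0^T\|\nabla v\|^2dt\le\mathbb E\|u_0\|^2+CT\qquad(T>0), \tag{7}$$

$$\sum_{j=0}^{T-1}\mathbb E\sup_{[j,j+1]}\|v\|^2\le C(\mathbb E\|u_0\|^2+T)\qquad(T\in\mathbb N), \tag{8}$$

$$\mathbb E\int_0^T|f^i(u)-f_N^i(u)|\,dt\le C_iN^{-\theta}(\mathbb E\|u_0\|^2+T)\qquad(N\ge N(i)). \tag{9}$$

*The constants $C,C_i,N(i)$ do not depend on $m,n,T,u_0$.*

Sections 3–5 prove this proposition.

**Conventions.** The frequency indices $J,K,M,N$ are dyadic. A large dyadic $N_0$ will be fixed in Section 5. Until then, **implicit constants are independent of $N_0$**, as well as of $m,n,T,u_0$.

If $m<8N_0$, the proposition follows from Itô's formula with $Z=0$. So assume $m\ge8N_0$. Let $N_1$ be the largest dyadic number with $4N_1\le n$. Then $m\le N_1$. Let $\mathcal N$ be the set of dyadic numbers in $[N_0,N_1]$.

Put $\tilde\Delta_N=P_{2N}-P_{N/4}$ and $A_N=\mathbb P\tilde\Delta_N$. Their symbols are supported in $N/4\le|k|\le4N$, and $\tilde\Delta_N\Delta_N=\Delta_N$. For $y\in\mathbb T^d$, $|y|$ is the distance to $0$.

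We use the standard kernel bounds. For every $b$, the kernels of $P_N,\Delta_N,\tilde\Delta_N,A_N$ are $O(N^d(1+N|y|)^{-b})$. The kernels of $e^{t\Delta}\tilde\Delta_N$ and $e^{t\Delta}\Delta_N\mathbb P\operatorname{div}$ obey the same bound multiplied by $e^{-cN^2t}$ and $Ne^{-cN^2t}$, respectively.

Define

$$X_t=\int_0^te^{(t-r)\Delta}dW_r^m,\qquad X_N=\Delta_NX,\qquad \mathcal JS(t)=-\int_0^te^{(t-r)\Delta}\mathbb P\operatorname{div}S(r)\,dr .$$

The Gaussian field $X_N$ has variance $O(N^{2\kappa})$. Its increments have variance $O(N^{2\kappa+2}(|t-t'|+|x-x'|^2))$. Kolmogorov's criterion on $O(N^{d+2})$ parabolic cubes and a union bound give, for all $p<\infty$ and $\kappa'>\kappa$,

$$\sup_{t\ge0}\Big\|\sup_{(t-1)_+\le r\le t}\|X_N(r)\|_\infty\Big\|_{L^p(\Omega)}\lesssim_{p,\kappa'}N^{\kappa'}. \tag{10}$$

## 3. A truncated model

For a vector or matrix $z$, let $\Theta_\lambda(z)=z\chi(|z|/\lambda)$. This smooth map is Lipschitz uniformly in $\lambda$. It is the identity for $|z|\le\lambda$, and $|\Theta_\lambda(z)|\le\min(|z|,2\lambda)$.

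Given continuous vector fields $\zeta=(\zeta_N)_{N\in\mathcal N}$, define

$$\eta_N=\Theta_{N^\beta}(\zeta_N),\qquad Z_N=A_N\eta_N,\qquad Z_{\le N}=\sum_{M\le N}Z_M,\qquad Z=\sum_NZ_N,$$

with $Z_N=0$ for $N\notin\mathcal N$. We always have $\|Z_N\|_\infty\lesssim N^\beta$. Writing $a\odot b=a\otimes b+b\otimes a$, put

$$\pi_N=Z_N\odot Z_{\le N/32},\qquad \tau_N=Z_N\otimes Z_N+\sum_{N/16\le M<N}Z_N\odot Z_M .$$

Then $Z_{\le N}\otimes Z_{\le N}=\sum_{M\le N}(\pi_M+\tau_M)$. The spectrum of $\pi_N$ lies in $N/8\le|k|\le5N$, and that of $\tau_N$ in $|k|\le8N$.

Let $\ell_N$ be the dyadic number in $[N^\alpha,2N^\alpha)$. We modify $Z\otimes Z$ by deleting $P_{\ell_N}\tau_N$ and truncating the other blocks of $\tau_N$:

$$S[\zeta]=\sum_{N\in\mathcal N}\Big(\pi_N+\sum_{\ell_N<K\le8N}\tilde\Delta_K\Theta_{K^{5/4}}(\Delta_K\tau_N)\Big). \tag{11}$$

The only terms contributing to $\Delta_MS$ are:

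* the $\pi_N$ with $M/10\le N\le16M$;
* the $\tau$-terms with $M/8\le K\le8M$ and $M/64\le N\le(8M)^{1/\alpha}$.

Hence, for every time-dependent $\zeta$,

$$\|\Delta_MS\|_\infty\lesssim M^{2\beta}+M^{5/4}\log(2M)\lesssim M^{4/3},\qquad \|\Delta_M\mathcal JS\|_\infty\lesssim M^{1/3}. \tag{12}$$

Take $N_0$ so large that $\|\Delta_M\mathcal JS\|_\infty\le M^\beta/2$ for $M\ge N_0$.

Consider continuous solutions of

$$\zeta_N=X_N+\Delta_N\mathcal JS[\zeta]+g_N,\qquad N\in\mathcal N, \tag{13}$$

where $g=(g_N)$ is an error term, set to zero outside $\mathcal N$. The map $S$ is globally Lipschitz, with values in a finite-dimensional space. So for $g=0$ there is a unique solution $\bar\zeta$. It is a continuous, translation-equivariant function of $X$. Bars denote objects built from $\bar\zeta$.

To compare $\zeta$ with $\bar\zeta$ near the origin, define

$$\omega_K(y)=K^d(1+K|y|)^{-d-2},\qquad [F]_K=\int|F|\,\omega_K .$$

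Since $\omega_K(y+z)\le\omega_K(y)(1+K|z|)^{d+2}$, the convolution operators of Section 2 at frequencies $M\ge K/8$ satisfy their usual bounds in the norm $[\cdot]_K$. Also

$$|P_KF(0)|+|\Delta_KF(0)|\lesssim[F]_K\lesssim\min(\|F\|_\infty,K^{d/2}\|F\|).$$

Set

$$D_M=Z_M-\bar Z_M,\qquad \delta_K(t)=\sum_MM^s[D_M(t)]_K,\qquad \gamma_K(t)=\sum_{M\ge K}M^s[g_M(t)]_K .$$

Below, $*$ is convolution in time, with functions extended by zero to $t<0$. The letter $\nu$ denotes a deterministic positive measure on $[0,\infty)$ of mass $O(1)$, which may depend on $N$.

**Lemma 2 (stability).** *For $N_0$ large, every solution of (13) satisfies the following for all $N\in\mathcal N$.*

*(a) If $K>\ell_N$, then*

$$|\Delta_K(\tau_N-\bar\tau_N)(t,0)|\lesssim K^{3/20}\big(K+\nu*\gamma_K(t)\big).$$

*(b) With $\ell=\ell_N$,*

$$|P_\ell(\tau_N-\bar\tau_N)(t,0)|\lesssim N^\beta\!\!\sum_{N/16\le M\le N}\!\![g_M(t)]_\ell+N^{-1/12}\big(\ell+\nu*\gamma_\ell(t)\big)+\Xi_N(t).$$

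*Here $\Xi_N\ge0$ depends only on $X$, and $\sup_t\|\Xi_N(t)\|_{L^2(\Omega)}\lesssim N^{-1/4}$.*

*Proof.* (a) For any $K\ge1$, the bounds on $Z_M$ and $\bar Z_M$ give

$$[\pi_N-\bar\pi_N]_K\lesssim N^\beta\delta_K,\qquad [\tau_N-\bar\tau_N]_K\lesssim N^{\beta-s}\!\!\sum_{N/16\le M\le N}\!\!M^s[D_M]_K. \tag{14}$$

Let $M\ge K$. For $N\le(8M)^{1/\alpha}$, (6) gives $N^{\beta-s}\lesssim M^{3/20}$. So the $\tau$-terms of $S-\bar S$ that contribute at frequency $M$ have total $[\cdot]_K$-norm $O(M^{3/20}\delta_K)$. Adding the $\pi$-terms,

$$[\Delta_M(S-\bar S)]_K\lesssim M^\beta\delta_K. \tag{15}$$

The indices $M<K$ contribute $O(K^{s+\beta})=O(K)$ to $\delta_K$. For the others, subtract the two equations (13) and use (15). This gives

$$\delta_K\le C(K+\gamma_K)+\mathsf k*\delta_K,\qquad \mathsf k(t)=C\sum_{M\in\mathcal N}M^{s+\beta+1}e^{-cM^2t}.$$

Since $\|\mathsf k\|_{L^1}\lesssim N_0^{s+\beta-1}$, we may assume $\|\mathsf k\|_{L^1}\le\frac12$. The function $\delta_K$ is bounded, so iteration yields

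$$\delta_K\lesssim K+\nu*\gamma_K\qquad\text{for every }K\ge1. \tag{16}$$

If $K>\ell_N$, then $N^{\beta-s}\le K^{3/20}$. Now (14) and (16) prove (a).

(b) Write $M\sim N$ for $M\in\mathcal N\cap[2^{-8}N,16N]$. Let $R=N^{1/5}$. For large $N_0$ we have $\ell\le R\le M/32$ whenever $M\sim N$. Put

$$\mathsf k_N(t)=N^2e^{-cN^2t},\qquad Y_M=\Delta_M\mathcal JS,\qquad X^\sharp=\sum_{M\sim N}\|X_M\|_\infty .$$

Let $I(t)$ be the indicator that $\|X_M(t)\|_\infty>M^\beta/2$ for some $M\sim N$. By (10), $I(1+X^\sharp)$ is $O(N^{-10})$ in $L^2(\Omega)$, uniformly in time.

If $I(t)=1$, the left side of (b) is $O(N^2I(t))$, and we include this term in $\Xi_N$. Assume from now on that $I(t)=0$.

*Step 1: reduction to terms containing $X$.* At time $t$ we have $|X_M+Y_M|\le M^\beta$ and $|X_M+\bar Y_M|\le M^\beta$ for $M\sim N$. Therefore

$$\bar Z_M=X_M+\bar Y_M,\qquad Z_M=X_M+Y_M+g_M',\qquad [g_M']_\ell\lesssim[g_M]_\ell ,$$

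and all summands are $O(N^\beta)$ in $L^\infty$.

Insert these expressions into $\tau_N-\bar\tau_N$. The terms containing $g'$ give the first term of (b). By (15), $[Y_M-\bar Y_M]_\ell\lesssim N^{\beta-1}\mathsf k_N*\delta_\ell$. By (12), the terms $Y_M\otimes Y_{M'}-\bar Y_M\otimes\bar Y_{M'}$ therefore contribute $O(N^{\beta-2/3}\mathsf k_N*\delta_\ell)$.

Up to transposition, what remains is a bounded number of terms

$$P_\ell\Big(X_M(t)\otimes\int_0^t\mathcal K_{t-r}(S-\bar S)(r)\,dr\Big)(0), \tag{17}$$

where $\mathcal K_t=-e^{t\Delta}\Delta_{M'}\mathbb P\operatorname{div}$ and $M,M'\in\mathcal N\cap[N/16,N]$.

*Step 2: isolating the low modes.* Let $w=\sum_{J\le R}D_J$. For $J\sim N$,

$$\pi_J-\bar\pi_J=X_J\odot w+D_J\odot Z_{\le J/32}+\bar Z_J\odot(D_{\le J/32}-w)+(\bar Z_J-X_J)\odot w .$$

The $[\cdot]_\ell$-norms of the last three terms are bounded, up to constants, by

$$N^{\beta-s}\delta_\ell,\qquad N^{\beta-s/5}\delta_\ell,\qquad N^{1/3}\delta_\ell+N^2I(1+X^\sharp).$$

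The relevant $\tau$-terms of $S-\bar S$ are $O(N^{3/20}\delta_\ell)$. Every exponent in front of $\delta_\ell$ here is below $0.41$, and $\beta-1+0.41<-1/12$. So in (17) we may replace $S-\bar S$ by $\sum_{J\sim N}X_J\odot w$, at a cost

$$O\big(N^{-1/12}\mathsf k_N*\delta_\ell+N^2\mathsf k_N*(I(1+X^\sharp))\big).$$

The first term is handled by (16), as is the term $N^{\beta-2/3}\mathsf k_N*\delta_\ell$ from Step 1. The second goes into $\Xi_N$.

*Step 3: a commutator.* We have the deterministic bounds $\|w\|_\infty\lesssim R^\beta$ and $\|\nabla w\|_\infty\lesssim R^{1+\beta}$. Let $\mathbf e_j$ be the coordinate vectors of $\mathbb R^d$. The kernel bound gives

$$\mathcal K_{t-r}(X_J\odot w)=\sum_jw^j\,\mathcal K_{t-r}(X_J\odot\mathbf e_j)+O\big(e^{-cN^2(t-r)}R^{1+\beta}X^\sharp(r)\big).$$

The error contributes $O(N^{\beta-2}R^{1+\beta}\mathsf k_N*X^\sharp)$ to (17). This depends only on $X$ and is $O(N^{-1/2})$ in $L^2(\Omega)$, so it goes into $\Xi_N$.

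*Step 4: the resonant term.* It remains to bound $\int_0^tP_\ell(w^j(r)\rho_{t,r})(0)\,dr$, where

$$\rho_{t,r}=X_M(t)\otimes\mathcal K_{t-r}(X_J(r)\odot\mathbf e_j).$$

The product of $w^j$ with the kernel of $P_\ell$ has spectrum in $|k|\le6R$ and $L^1$ norm $O(R^\beta)$. So the integral is at most

$$CR^\beta\int_0^t\sum_{|k|\le6R}|\hat\rho_{t,r}(k)|\,dr, \tag{18}$$

which depends only on $X$.

The two-time covariance symbol of $X$ is even and $O(|k|^{2\kappa-d})$. The symbol of $\mathcal K$ is odd. Hence $\mathbb E\rho_{t,r}=0$. Wick's formula and $4\kappa<d$ now give

$$\mathbb E|\hat\rho_{t,r}(k)|^2\lesssim N^2e^{-2cN^2(t-r)}N^dN^{4\kappa-2d}\le N^2e^{-2cN^2(t-r)}.$$

Thus (18) has $L^2(\Omega)$ norm $O(R^{\beta+d}N^{-1})=O(N^{-1/4})$. We include it in $\Xi_N$. ∎

**Lemma 3 (fluctuations).** *Let $c_N(t)=\mathbb E\bar\tau_N(t,0)$. Uniformly in $t$, for $K>\ell_N$ and $p<\infty$,*

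$$\|\Delta_K\bar\tau_N(t,0)\|_{L^p(\Omega)}\lesssim_pK^{23/20},\qquad \|P_{\ell_N}\bar\tau_N(t,0)-c_N(t)\|_{L^2(\Omega)}\lesssim N^{-\theta}.$$

*Proof.* We use Borell's inequality [Bo] in the following form. If a set in Wiener space has probability at least $1/4$, the complement of its Cameron–Martin $r$-neighbourhood has outer probability at most $Ce^{-r^2/4}$.

Suppose that $|F(\omega+h)-F(\omega)|\le\lambda(1+|h|)$ for all Cameron–Martin vectors $h$, of norm $|h|$, and all $\omega$ in a set $\Omega_0$ of probability at least $3/4$. Let $\mathsf m$ be a median of $F$. Applying Borell's inequality to $\Omega_0\cap\{F\le\mathsf m\}$ and $\Omega_0\cap\{F\ge\mathsf m\}$ gives (compare [FO])

$$\|F-\mathbb EF\|_{L^p}\lesssim_p\lambda. \tag{19}$$

The field $X$ is a continuous linear function of finitely many Brownian paths. A shift by $h$ changes it to $X+x^h$, and Cauchy–Schwarz gives $\sup_t\|\Delta_Mx^h_t\|\lesssim M^{\kappa-d/2}|h|$. The shifted $\bar\zeta$ solves (13) with the unshifted $X$ and with $g_M=\Delta_Mx^h$. Since $s+\kappa<1\le d/2$,

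$$[g_M]_K\lesssim K^{d/2}M^{\kappa-d/2}|h|,\qquad \gamma_K\lesssim K|h| .$$

By Lemma 2(a), (19) applies to the entries of $\Delta_K\bar\tau_N(t,0)$ with $\lambda\lesssim K^{23/20}$. Their mean is zero, because $\mathbb E\bar\tau_N(t,x)$ does not depend on $x$.

For the second bound, take $\Omega_0=\{\Xi_N(t)\le CN^{-1/4}\}$. Lemma 2(b) gives

$$\lambda\lesssim N^{2\beta-d/2+\alpha d/2}+N^{\alpha-1/12}+N^{-1/4},$$

which is $O(N^{-\theta})$ by (6). ∎

## 4. The model in Lagrangian frames

Let $u$ solve (3). For labels $a\in\mathbb T^d$ consider the coupled system

$$\begin{aligned}
&\dot\Phi^a_t=v(t,\Phi_t^a),\qquad \Phi^a_0=a,\\
&dU^a=\big(\Delta U^a-v(t,\Phi_t^a)\cdot\nabla U^a-\mathbb P\operatorname{div}S[\zeta]\big)dt+dW^m,\qquad U^a_0=0,\\
&\zeta_N(t,\Phi_t^a)=(\Delta_NU_t^a)(\Phi_t^a),\qquad v=u-Z[\zeta].
\end{aligned} \tag{20}$$

Each $U^a$ is a field on the whole torus, advected by a spatially *constant* velocity.

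**Solvability.** The stress $S$ depends only on the $Z_N$. These are determined by finitely many coefficients

$$\hat\eta_N(k)=\int e^{-ik\cdot\Phi^a}\,\Theta_{N^\beta}\big((\Delta_NU^a)(\Phi^a)\big)\,da .$$

Take this formula as the definition of $\hat\eta_N$. Then (20) is, path by path, a locally Lipschitz ODE for $a\mapsto(\Phi^a-a,U^a-W^m)$, in the Banach space of continuous maps from $\mathbb T^d$ to a finite-dimensional space.

The fields $Z$ and $S$ are bounded by constants depending on $n$, and the equation for $U^a$ is linear given $v$ and $S$. So the solution is global, and it is adapted. As $v$ is smooth in space and divergence-free, $a\mapsto\Phi_t^a$ is a volume-preserving diffeomorphism. Hence the formula agrees with the last line of (20). Note that $Z\in\Pi_nH$ and $Z_0=0$.

For random functions of $(t,x)$ or of $(t,a)$, write

$$\|F\|_*^2=\mathbb E\int_0^T\!\!\int_{\mathbb T^d}|F|^2,\qquad \mathcal G=\sqrt T+\|\nabla v\|_*<\infty .$$

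The substitution $x=\Phi_t^a$ preserves $\|\cdot\|_*$.

**The moving frame.** Fix $a$. Put $\zeta^a(t,y)=\zeta(t,\Phi_t^a+y)$ and $W^a_t=\int_0^t(dW_r^m)(\Phi_r^a+\cdot)$. Translations are orthogonal and commute with the covariance of $W^m$. By Lévy's theorem, $W^a$ has the law of $W^m$. The chain rule gives

$$U_t^a(\Phi_t^a+\cdot)=X_t^a+\mathcal JS[\zeta^a](t), \tag{21}$$

where $X^a$, the stochastic convolution of $W^a$, **has the law of $X$**. No independence between $X^a$ and $v$ is used below.

For $N\in\mathcal N$ let $R_N^a(t)=\sup_{(t-1)_+\le r\le t}\|\Delta_NU_r^a\|_\infty$. By (10), (12) and (21),

$$\mathbb E\big[(1+R_N^a(t))^2\,\mathbf 1_{\{R_N^a(t)>N^\beta\}}\big]\lesssim N^{-100}. \tag{22}$$

Write $U_t^{[x]}$ for the field $U_t^a$ with $\Phi_t^a=x$, and put

$$\Gamma_N(t,x,y)=\big\|\Delta_N\big(U_t^{[x+y]}-U_t^{[x]}\big)\big\|_\infty .$$

**Lemma 4 (nearby particles).** *For $N\in\mathcal N$ and $y\in\mathbb T^d$,*

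$$\|\Gamma_N(\cdot,\cdot,y)\|_*\lesssim N^{\beta-2}(\log N)^2(1+N|y|)\,\mathcal G .$$

*Proof.* The left side is subadditive in $y$, so assume $|y|\le1/N$. Let $G$ be a suitable constant multiple of the Hardy–Littlewood maximal function of $|\nabla v|$. We use the standard bounds

$$|v(x)-v(x')|\le|x-x'|\big(G(x)+G(x')\big),\qquad \|G\|\lesssim\|\nabla v\| .$$

Let $a,a'$ be the particles located at $x,x+y$ at time $t$. Put

$$\sigma=\min(t,N^{-2}\log^2N),\qquad Q=\int_{t-\sigma}^t\big(G(r,\Phi_r^a)+G(r,\Phi_r^{a'})\big)dr,$$

and $R=R_N^a(t)+R_N^{a'}(t)$. The noise cancels in $\Psi=\Delta_N(U^{a'}-U^a)$, which satisfies

$$\partial_r\Psi=\Delta\Psi-\dot\Phi^a\cdot\nabla\Psi-(\dot\Phi^{a'}-\dot\Phi^a)\cdot\nabla\Delta_NU^{a'},\qquad\Psi_0=0 .$$

Suppose $Q\le1$. By Gronwall's lemma, run backwards, the two particles stay within distance $e|y|$ on $[t-\sigma,t]$. Therefore $\int_{t-\sigma}^t|\dot\Phi^{a'}-\dot\Phi^a|\lesssim Q/N$. The constant drift $\dot\Phi^a$ only translates $\Psi$. So Duhamel's formula and Bernstein's inequality give

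$$\|\Psi_t\|_\infty\lesssim R\big(e^{-c\log^2N}+Q\big).$$

We also always have $\|\Psi_t\|_\infty\le R$, which covers the case $Q>1$. In all cases, then,

$$\Gamma_N\lesssim N^\beta\big(e^{-c\log^2N}+Q\big)+R\,\mathbf 1_{\{R>2N^\beta\}} .$$

Volume preservation and Young's inequality in time give $\|Q\|_*\lesssim N^{-2}(\log N)^2\|\nabla v\|_*$. For the last term, change variables from $x$ to $a$ or $a'$ and apply (22). ∎

**Lemma 5 (stress error).** *We have*

$$\|P_{\ell_N}\tau_N-c_N\|_*\lesssim N^{-\theta}\mathcal G,\qquad \Big\|Z\otimes Z-S-\sum_{N\in\mathcal N}c_N\Big\|_*\lesssim N_0^{-\theta}\mathcal G .$$

*Proof.* By (21), $\zeta^a$ solves (13) with $X^a$ in place of $X$, and with

$$g_M^a(t,y)=\Delta_M\big(U_t^{[x+y]}-U_t^{[x]}\big)(x+y),\qquad x=\Phi_t^a .$$

In particular $|g_M^a(t,y)|\le\Gamma_M(t,\Phi_t^a,y)$. Lemma 4 and $s+\beta<1$ give, for $M\ge K$,

$$\big\|[g_M^a]_K\big\|_*\lesssim M^{\beta-1}(\log M)^2K^{-1}\mathcal G,\qquad \|\gamma_K^a\|_*\lesssim K^{-1}\mathcal G .$$

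The objects $\bar\tau_N^a$ and $\Xi_N^a$ built from $X^a$ have the laws of $\bar\tau_N$ and $\Xi_N$. Apply Lemmas 2(b) and 3 in each frame and integrate over $a$:

$$\|P_{\ell_N}\tau_N-c_N\|_*\lesssim\big(N^{2\beta-1-\alpha}\log^2N+N^{\alpha-1/12}+N^{-1/4}+N^{-\theta}\big)\mathcal G .$$

By (6), this proves the first bound.

For $K>\ell_N$, Lemma 2(a) gives $|\Delta_K\tau_N(t,\Phi_t^a)|\le F_1+F_2$, where

$$F_1=|\Delta_K\bar\tau_N^a(t,0)|+CK^{23/20},\qquad F_2=CK^{3/20}\nu*\gamma_K^a .$$

Hence, at this point,

$$\big|\Delta_K\tau_N-\Theta_{K^{5/4}}(\Delta_K\tau_N)\big|\le2F_1\mathbf 1_{\{2F_1>K^{5/4}\}}+2F_2 .$$

Since $23/20<5/4$, Lemma 3 with large $p$ bounds the $\|\cdot\|_*$-norm of the first term by $CK^{-1}\sqrt T$. The second term has norm $O(K^{-17/20}\mathcal G)$.

Finally, $\tau_N=P_{\ell_N}\tau_N+\sum_{\ell_N<K\le8N}\tilde\Delta_K\Delta_K\tau_N$. Compare with (11), and sum over $K>\ell_N$ and $N\ge N_0$. ∎

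**Lemma 6 (top frequencies).** *We have $\|Z_N\|_\infty\lesssim m^{2+\beta}N^{-2}$ and $\|(1-P_{N_1})S\|_\infty\lesssim1$.*

*Proof.* Let $\Lambda=\max_{N\in\mathcal N}N^2\sup_t\|\eta_N\|_\infty$, which is finite. Since $|\Theta_\lambda(z)|\le|z|$,

$$\|\Delta_MS\|_\infty\lesssim\sum_{N\ge M/64}N^\beta\|Z_N\|_\infty\lesssim M^{\beta-2}\Lambda .$$

If $M>2m$, then $X_M^a=0$, and (21) gives $\|\eta_M\|_\infty\lesssim M^{\beta-3}\Lambda$. If $M\le2m$, then $M^2\|\eta_M\|_\infty\lesssim m^{2+\beta}$. Thus $\Lambda\le Cm^{2+\beta}+CN_0^{\beta-1}\Lambda$, and $\Lambda\lesssim m^{2+\beta}$ for large $N_0$.

Since $N_1\ge m^2/8$, we conclude that $\|(1-P_{N_1})S\|_\infty\lesssim N_1^{\beta-2}m^{2+\beta}\lesssim m^{3\beta-2}\le1$. ∎

## 5. Proof of Proposition 1

The bound on $\Delta_NZ$ holds by construction.

**Step 1: the equation for $Z$.** Put $\lambda_N(t,x)=(\Delta\Delta_NU_t^{[x]})(x)$. By (20),

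$$d\big[\zeta_N(t,\Phi_t^a)\big]=(\lambda_N-\Delta_N\mathbb P\operatorname{div}S)(t,\Phi_t^a)\,dt+(\Delta_NdW^m)(\Phi_t^a).$$

For a smooth test function $\varphi$, apply Itô's formula to $\varphi(\Phi_t^a)\,\Theta_{N^\beta}(\zeta_N(t,\Phi_t^a))$ and integrate over $a$. This gives, in the sense of distributions,

$$d\eta_N+\partial_j(v^j\eta_N)\,dt=(\lambda_N-\Delta_N\mathbb P\operatorname{div}S+b_N)\,dt+(\mathrm{Id}+\sigma_N)\Delta_NdW^m ,$$

where

$$\sigma_N=D\Theta_{N^\beta}(\zeta_N)-\mathrm{Id},$$

$$b_N=\sigma_N(\lambda_N-\Delta_N\mathbb P\operatorname{div}S)+\tfrac12\sum_{|k_i|\le m}q(k_i)\,D^2\Theta_{N^\beta}(\zeta_N)[\Delta_Ne_i,\Delta_Ne_i].$$

At the point $\Phi_t^a$, the quantities $\sigma_N$, $b_N$ and $\zeta_N-\eta_N$ vanish unless $R_N^a>N^\beta$. They are all $O(N^4(1+R_N^a))$. So (22) gives

$$\|\sigma_N\|_*+\|b_N\|_*+\|\zeta_N-\eta_N\|_*\lesssim N^{-40}\sqrt T. \tag{23}$$

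Apply $A_N$ and sum over $N\in\mathcal N$. Using $m\le N_1$, we get

$$\begin{aligned}dZ+\mathbb P(v\cdot\nabla Z)\,dt={}&\Big(\Delta Z-(P_{N_1}-P_{N_0/2})\mathbb P\operatorname{div}S+\sum_Nr_N\Big)dt\\&+(1-P_{N_0/2})\,dW^m+d\mathcal M .\end{aligned} \tag{24}$$

Here $\mathcal M=\sum_NA_N\int\sigma_N\Delta_NdW^m$ is an $H$-valued martingale, with $\mathbb E\langle\mathcal M\rangle_T\lesssim T$ by (23). The remainders are

$$r_N=\mathbb P\partial_j\big(v^jA_N\eta_N-A_N(v^j\eta_N)\big)+A_N\big(\lambda_N-\Delta P_{4N}\eta_N+b_N\big).$$

For the first part of $r_N$, use $\|v(\cdot+y)-v\|\le|y|\,\|\nabla v\|$ and $\|\eta_N\|_\infty\le2N^\beta$. These give

$$\|v^jA_N\eta_N-A_N(v^j\eta_N)\|\lesssim N^{\beta-1}\|\nabla v\| .$$

For the second part, let $\psi$ be the kernel of $\Delta P_{4N}$, which is even. Then

$$|\lambda_N-\Delta P_{4N}\zeta_N|(t,x)\le\int|\psi(y)|\,\Gamma_N(t,x,y)\,dy .$$

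By Lemma 4, this has $\|\cdot\|_*$-norm $O(N^\beta(\log N)^2\mathcal G)$. The operator $A_N:L^2\to H^{-1}$ has norm $O(1/N)$. Together with (23), we obtain

$$\big\||\nabla|^{-1}r_N\big\|_*\lesssim N^{\beta-1}(\log N)^2\mathcal G. \tag{25}$$

**Step 2: the energy estimate.** We have $u\cdot\nabla u=u\cdot\nabla v+v\cdot\nabla Z+\operatorname{div}(Z\otimes Z)$. Apply $\Pi_n$ to (24) and subtract it from (3). The term $v\cdot\nabla Z$ cancels, leaving

$$dv=\big(\Delta v-\Pi_n\mathbb P(u\cdot\nabla v)-\Pi_nF\big)dt+d\mathcal M',\qquad v_0=u_0,$$

where $\mathcal M'=P_{N_0/2}W^m-\mathcal M$ and

$$F=\mathbb P\operatorname{div}\big(Z\otimes Z-S+(1-P_{N_1})S+P_{N_0/2}S\big)+\sum_Nr_N .$$

The divergence removes spatial constants, in particular the $c_N(t)$. So Lemmas 5 and 6, (12) and (25) give

$$\big\||\nabla|^{-1}F\big\|_*\le C_1N_0^{-\theta}\mathcal G+C_1N_0^{4/3}\sqrt T,$$

with $C_1$ independent of $N_0$.

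**Now fix $N_0$** so large that $C_1N_0^{-\theta}\le1/4$ and all earlier requirements hold. From here on, constants may depend on $N_0$. We obtain

$$2\,\mathbb E\int_0^T|\langle F,v\rangle|\,dt\le\|\nabla v\|_*^2+CT,\qquad \mathbb E\langle\mathcal M'\rangle_T\le CT. \tag{26}$$

Since $\langle u\cdot\nabla v,v\rangle=0$, Itô's formula reads

$$d\|v\|^2+2\|\nabla v\|^2dt=-2\langle F,v\rangle\,dt+d\langle\mathcal M'\rangle+2\langle v,d\mathcal M'\rangle .$$

Taking expectations proves (7).

For (8), integrate this identity between two times in $[j,j+1]$. Average over one time and take the supremum over the other. The Burkholder–Davis–Gundy, Young and Poincaré inequalities give

$$\mathbb E\sup_{[j,j+1]}\|v\|^2\lesssim\mathbb E\int_j^{j+1}\big(\|\nabla v\|^2+|\langle F,v\rangle|\big)dt+\mathbb E\big(\langle\mathcal M'\rangle_{j+1}-\langle\mathcal M'\rangle_j\big).$$

The supremum absorbed in this step has finite expectation, because $Z$ is bounded and $u$ solves (3). Sum over $j$ and use (7) and (26).

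**Step 3: the nonlinearity.** We first show that, for $N\ge2N_0$,

$$\|P_NZ-Z_{\le N}\|_*\lesssim N^{-2/3}\mathcal G. \tag{27}$$

The difference equals $\sum T_M\eta_M$, summed over $M\in\mathcal N\cap[N/2,4N]$, where $T_M=(P_N-\mathbf 1_{M\le N})A_M$.

* If $4N>N_1$, then $m^2\lesssim N$, and Lemma 6 bounds the sum uniformly by $CN^{\beta/2-1}$.
* If $4N\le N_1$, then $\sum T_M\Delta_MU=0$ for every smooth $U\in H$. At the point $x$, subtract this identity with $U=U_t^{[x]}$. Lemma 4 and (23) bound the result by $CN^{\beta-2}(\log N)^2\mathcal G$.

This proves (27).

Now let $N\ge2N_0$, $N>8|k_i|$ and $N^\alpha\ge|k_i|$. Expand $u\otimes u-P_Nu\otimes P_Nu$ with $u=v+Z$, and test against $\nabla e_i$. There are four contributions.

1. The terms quadratic in $v$ are at most $C_iN^{-1}\|\nabla v\|^2$.
2. Since $\|Z\|_{H^{-2/3}}\lesssim1$, the mixed terms are at most
$$C_i\big(\|(1-P_N)v\|_{H^{2/3}}\|Z\|_{H^{-2/3}}+\|v\|_{H^1}\|(1-P_N)Z\|_{H^{-1}}\big)\le C_iN^{-1/3}\|\nabla v\| .$$
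3. The term $Z\otimes Z-Z_{\le N}\otimes Z_{\le N}$ gives exactly $\sum_{M\in\mathcal N,\,M>N}\langle P_{\ell_M}\tau_M-c_M,\nabla e_i\rangle$, which Lemma 5 controls.
4. The term $Z_{\le N}\otimes Z_{\le N}-P_NZ\otimes P_NZ$ is $O(N^\beta|P_NZ-Z_{\le N}|)$, which (27) controls.

Hence the left side of (9) is at most $C_iN^{-\theta}\mathcal G^2$. With (7), this proves (9). ∎

## 6. Proof of Theorem A

**(i)** Let $u^m$ solve (3) with $n=m^2$ and initial law $\mu_0\circ\Pi_n^{-1}$. By (8), $\sup_{t\le T}\|u^m_t\|_{H^{-2/3}}$ is bounded in $L^2(\Omega)$, uniformly in $m$. For $m\ge|k_i|$ and $t,t'\le T$,

$$\begin{aligned}|u_i^m(t)-u_i^m(t')|\le{}& C_{i,N}|t-t'|\Big(1+\sup_{[0,T]}\|u^m\|_{H^{-1}}^2\Big)\\&+\int_0^T|f^i-f_N^i|(u^m)\,dr+|W_i(t)-W_i(t')| .\end{aligned}$$

By (9), the integral is small in probability for large $N$, uniformly in $m$. So each coordinate is tight in $C([0,T])$. The embedding $H^{-2/3}\subset H^{-1}$ is compact, so $(u^m)$ is tight in $C([0,\infty);H^{-1})$.

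Let $(u,(B_i))$ be a subsequential limit in law of $(u^m,(B_i))$. The $B_i$ are Brownian motions for the joint filtration, because independence of increments from the past passes to weak limits.

Each $f_N^i$ is continuous on $H^{-1}$. Lower semicontinuity and (9) therefore give, for large $N$,

$$\mathbb E\int_0^T|f_{2N}^i(u)-f_N^i(u)|\,dt\le C_{i,T}N^{-\theta},$$

$$\mathbb E\sup_{t\le T}\Big|u_i(t)-u_i(0)-\int_0^t\big(-|k_i|^2u_i+f_N^i(u)\big)dr-W_i(t)\Big|\le C_{i,T}N^{-\theta}.$$

The first bound is summable over dyadic $N$. So $f_N^i(u)$ converges almost everywhere and in $L^1(\Omega\times[0,T])$. The second bound then shows that $u$ is a martingale solution. The finite-dimensional Itô formula gives (2) for its marginals.

The set $\mathcal B$ is compact in $H^{-1}$, so $\mathcal E_0$ and $\mathcal E_1$ are lower semicontinuous on $H^{-1}$. Proposition 1 gives $\mathcal E_j(u^m)\le\|v^m\|_{H^j}^2$. Hence (7) and Fatou's lemma give (4).

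**(ii)** By its energy identity and the Krylov–Bogoliubov theorem, (3) has a stationary solution $u^m$ with finite second moment. This moment depends on $m$. Apply Proposition 1 to $u^m$, divide (7)–(9) by $T$, and let $T\to\infty$ with $m$ fixed. The initial energy drops out, and stationarity of $u^m$ gives

$$\mathbb E\,\mathcal E_1(u^m_0)\le C,\qquad \mathbb E\sup_{[0,1]}\|u^m\|_{H^{-2/3}}^2\le C,\qquad \mathbb E|f^i-f_N^i|(u_0^m)\le C_iN^{-\theta}.$$

These bounds are uniform in $m$. The compactness argument of (i) applies unchanged, and the limit is stationary. ∎

## 7. Proof of Theorem B

In this section $\pi_n$ is the projection onto $\operatorname{span}(e_1,\dots,e_n)$, $W=\sum\sqrt{2a^i}B_ie_i$, and $\|\cdot\|=\|\cdot\|_H$.

**Gaussian moments.** The vector $O_{t_0}$ is Gaussian in $E$, and $\pi_nO_{t_0}$ is its conditional expectation given $B_1,\dots,B_n$. The coordinate variances of $O_t$ are at most a fixed multiple of those of $O_{t_0}$. Fernique's theorem, Jensen's inequality and the contraction principle give

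$$\sup_{n,t}\mathbb E\|\pi_nO_t\|_E^p<\infty\qquad\text{for all }p<\infty. \tag{28}$$

**Approximation.** Let $x=x^n$ be a weak solution of

$$dx=\Big(Ax+\sum_{i\le n}f^i(x,t)e_i\Big)dt+\pi_ndW$$

with initial law $\mu_0\circ\pi_n^{-1}$. It exists because the coefficients are continuous. It does not explode, by (5) with $z=0$.

**Restarting the stochastic convolution.** Take independent uniform variables $\xi_j\in[1,2]$, independent of everything else, and add them to the initial $\sigma$-field. Put $t^0=0$, and define $z^j$ and $t^{j+1}$ by

$$z_t^j=\int_{t^j}^te^{(t-r)A}\pi_ndW_r,\qquad \int_{t^j}^{t^{j+1}}\big(1+\|z_t^j\|_E^k\big)dt=\xi_j .$$

Let $J_j=\|z^j(t^{j+1})\|$. The pairs $(t^{j+1}-t^j,J_j)$ are i.i.d. and independent of $x_0$.

By (28) and Markov's inequality, $\Pr(t^1\le\delta)\le C\delta$. Also $t^1\le2$, so changing variables from $\xi_0$ to time gives

$$\mathbb EJ_0^p\le\mathbb E\int_0^2\|z_t^0\|^p\big(1+\|z_t^0\|_E^k\big)dt\le C_p .$$

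Let $\mathsf n=\min\{j:t^j>T\}$. For every $\lambda>0$,

$$\Pr(\mathsf n>j)\le e^{\lambda T}\big(\mathbb Ee^{-\lambda t^1}\big)^j\le e^{\lambda T}(C/\lambda)^j .$$

So $\mathsf n$ has all exponential moments, uniformly in $n$.

**Pathwise bound.** On $[t^j,t^{j+1}\wedge T]$ put $v=x-z^j$. By (5), Gronwall's lemma and $\xi_j\le2$, on this interval

$$\sup\|v\|^2+\int\|v\|_V^2\,dt\le C\big(1+\|x(t^j)\|^2\big).$$

In particular $1+\|x(t^{j+1})\|\le C(1+\|x(t^j)\|)+J_j$ whenever $t^{j+1}\le T$.

On the same interval, $y=x-\pi_nO$ equals $v-e^{(t-t^j)A}\pi_nO_{t^j}$. We have $\|\pi_nO_{t^j}\|\le\sum_{i<j}J_i$, and $\int_0^\infty\|e^{tA}h\|_V^2dt=\frac12\|h\|^2$ for $h\in H$. Iterating over $j$ gives

$$\sup_{t\le T}\|y_t\|+\|y\|_{L^2(0,T;V)}\le C^{\mathsf n}\Big(1+\sum_{j<\mathsf n}J_j\Big)(1+\|x_0\|).$$

The factor in front of $1+\|x_0\|$ is independent of $x_0$. By Hölder's inequality, all its moments are bounded uniformly in $n$.

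**The limit.** It follows that $\|x^n_t\|^{p_0}$ is uniformly integrable with respect to $\Pr\otimes\,dt$. The embedding $V\subset H$ is compact, and $\pi_nO\to O$ in $L^2(\Omega\times[0,T];H)$. Hence the measures $\operatorname{Law}(x_t^n)\,dt$ are tight on $H\times[0,T]$. Any limit disintegrates as $\mu_t\,dt$ and has finite $p_0$-th moment.

For a cylindrical test function $F$, Itô's formula gives (2) for the laws of $x^n$ once $n$ is large. The function $LF$ is continuous and $O(1+\|x\|^{p_0})$. By uniform integrability, (2) passes to the limit. ∎
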